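\documentclass[12pt]{amsart}
\usepackage[text={430pt,660pt},centering]{geometry}
\usepackage{amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\teps}{\tilde{\varepsilon}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ab}{{\overline{\mathbf{a}}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\osc}{osc}
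\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Homogenization of arbitrary coefficients]{Homogenization at an algebraic rate for arbitrary elliptic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every symmetric, uniformly elliptic, measurable coefficient field can be homogenized at an algebraic rate. Given a mesh size $h$, there is a field which is constant on each cell of the mesh, has almost the same ellipticity bounds, and whose solution operator is within $Ch^\alpha$ of the original one. No periodicity, stationarity, regularity or separation of scales is assumed. As a consequence, the iterative method of Armstrong, Hannukainen, Kuusi and Mourrat extends to arbitrary coefficients, with a deterministic contraction factor that does not depend on the size of the domain. We also prove that the classical upscaling rules fall short of this rate: Dirichlet cell problems on adaptively chosen cells converge only logarithmically in the worst case, and no rule with bounded oversampling converges for all fields.
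\end{abstract}

\maketitle

\section{Introduction}

\subsection{Informal summary of results}

We study the Dirichlet problem
\begin{equation}
\label{e.model}
\left\{
\begin{aligned}
& -\nabla \cdot \ba \nabla u = f && \text{in } U_r,\\
& u = w && \text{on } \partial U_r,
\end{aligned}
\right.
\end{equation}
where $U_r := rU$ is a dilation of a bounded Lipschitz domain $U \subseteq \Rd$, $d \ge 2$. The field $\ba$ is symmetric and uniformly elliptic, and is otherwise arbitrary.

If $\ba$ is periodic, or random, stationary and ergodic, then it can be replaced on large scales by a constant matrix. Armstrong, Hannukainen, Kuusi and Mourrat~\cite{AHKM} turned this fact into a solver for \eqref{e.model}, in which the homogenized equation serves as the coarse problem of a two-level iteration. For fields with a finite range of dependence, their iteration contracts with high probability. They asked for an adaptive version which contracts with probability one, and suggested that stationarity could then be relaxed to approximate local stationarity.

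Behind this problem is a more basic one, which is central to numerical homogenization. \emph{Does a general elliptic equation have a coarse equation of the same form, and how accurate can it be?} A general field may oscillate on all scales at once, so there is no evident cell on which to compute an effective coefficient.

We prove that a coarse equation always exists and is accurate to a power of the mesh size. With this equation as its coarse problem, the iteration of \cite{AHKM} contracts for every coefficient field. No form of stationarity is needed.

\subsection{Statement of the main results}

We fix $\Lambda > 1$ and $\delta \in (0,\frac12]$. We denote by $\Omega$ the set of measurable maps $\ba : \Rd \to \R^{d\times d}_{\mathrm{sym}}$ with $I \le \ba \le \Lambda I$, and by $\Omega_\delta$ the set of those with $(1-\delta) I \le \ba \le (\Lambda+\delta) I$. We write $L_\ba := -\nabla\cdot\ba\nabla$. A number is \emph{dyadic} if it belongs to $2^\Z$. For dyadic $\ell$, we let $\Q_\ell$ be the set of cubes $\ell(z + [0,1)^d)$, $z \in \Z^d$.

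Two fields are compared by testing their difference against solutions. Given a domain $V$ and a length $\ell$, we set
\[
\|u\|_{\ba,\ell}^2 := \int_V \big( \nabla u\cdot\ba\nabla u + \ell^2 |L_\ba u|^2 \big),
\]
and we let $\dd_\ell(\ba,\bb;V)$ be the smallest constant such that
\begin{equation}
\label{e.def.d}
\Big| \int_V \nabla u \cdot (\ba - \bb)\nabla v \Big| \le \dd_\ell(\ba,\bb;V)\, \|u\|_{\ba,\ell}\, \|v\|_{\bb,\ell}
\end{equation}
for all $u,v \in H^1_0(V)$ with $L_\ba u, L_\bb v \in L^2(V)$. This is the relative error made by using $\bb$ in place of $\ba$ on the scales above $\ell$.

\begin{theorem}[Homogenization of arbitrary coefficients]
\label{t.main}
For every $\ba \in \Omega$ and all dyadic $h \le \ell$, there exists $\ab \in \Omega_\delta$ with the following properties.
\begin{enumerate}
\item[(i)] The field $\ab$ is constant on each cube of $\Q_h$.
\item[(ii)] On each cube of $\Q_\ell$, it depends only on the restriction of $\ba$ to that cube.
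\item[(iii)] For every bounded Lipschitz domain $U$ and $r \ge \ell$,
\begin{equation}
\label{e.main}
\dd_\ell(\ba,\ab;U_r) \le C \Big(\frac h \ell\Big)^{\alpha},
\end{equation}
where $\alpha > 0$ and $C < \infty$ depend only on $(\delta,U,\Lambda,d)$.
\end{enumerate}
In particular, when $\ell = r = 1$, for every $f \in L^2(U)$ the solutions $u, \bar u \in H^1_0(U)$ of $L_\ba u = f = L_\ab \bar u$ satisfy
\begin{equation}
\label{e.L2}
\|u - \bar u\|_{L^2(U)} \le C h^\alpha \|f\|_{L^2(U)}.
\end{equation}
\end{theorem}

The next statement concerns the iteration of \cite[Theorem 1.1]{AHKM}, with the homogenized matrix replaced by the field $\ab$.

\begin{theorem}[$H^1$ contraction]
\label{t.contract}
Let $\ba$, $\ab$, $h$, $\ell$, $U$, $r$ be as in Theorem~\ref{t.main}, and set $\lambda := \ell^{-1}$. Let $u$ solve \eqref{e.model} with $f \in H^{-1}(U_r)$ and $w \in H^1(U_r)$. Given $v \in w + H^1_0(U_r)$, define $u_0,\bar u,\tilde u \in H^1_0(U_r)$ by
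\begin{align*}
(\lambda^2 + L_\ba) u_0 &= f - L_\ba v, \\
L_\ab \bar u &= \lambda^2 u_0, \\
(\lambda^2 + L_\ba)\tilde u &= (\lambda^2 + L_\ab)\bar u.
\end{align*}
Then $\hat v := v + u_0 + \tilde u$ satisfies, with $\alpha$ and $C$ depending only on $(\delta,U,\Lambda,d)$,
\[
\|\nabla(\hat v - u)\|_{L^2(U_r)} \le C (\lambda h)^\alpha \, \|\nabla (v-u)\|_{L^2(U_r)}.
\]
\end{theorem}

The estimate is deterministic and uniform in $u$, $v$ and $r$. With a constant coarse matrix, such uniformity fails even for the random checkerboard, as explained in \cite{AHKM}.

Babu\v{s}ka and Osborn \cite{BO} showed that standard finite elements can converge arbitrarily slowly for measurable coefficients. Theorem~\ref{t.main} implies that this can be repaired by changing only the coefficient.

\begin{corollary}[Finite elements]
\label{c.fem}
Let $U$ be a Lipschitz polytope and $\mathcal T$ a conforming, shape-regular triangulation of $U$ of mesh size $H \le 1$. For every $\ba \in \Omega$, there is a field in $\Omega_\delta$, constant on each element of $\mathcal T$, whose piecewise affine Galerkin solution $u_H \in H^1_0(U)$ satisfies
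\[
\|u - u_H\|_{L^2(U)} \le C H^\alpha \|f\|_{L^2(U)} \qquad \text{for every } f \in L^2(U).
\]
Here $u \in H^1_0(U)$ solves $L_\ba u = f$, and $\alpha > 0$ and $C$ depend only on $(\delta,U,\Lambda,d)$ and the shape regularity.
\end{corollary}

The construction of $\ab$ starts from an explicit adaptive procedure. For a cube $Q$ of side $\ell_Q$, let $\phi_{Q,i} \in H^1_0(Q)$ solve $\nabla\cdot\ba(e_i + \nabla\phi_{Q,i}) = 0$, and set
\begin{gather*}
\ba(Q) e_i := \fint_Q \ba(e_i + \nabla \phi_{Q,i}), \qquad \bg_{Q,i} := \ba(e_i + \nabla\phi_{Q,i}) - \ba(Q)e_i, \\
\err(Q) := \ell_Q^{-1} |Q|^{-\frac12} \sum_{i=1}^d \big( \|\phi_{Q,i}\|_{L^2(Q)} + \|\bg_{Q,i}\|_{H^{-1}(Q)} \big).
\end{gather*}
Given dyadic numbers $\ell$ and $\eta \le \frac12$, we treat each $Q_0 \in \Q_{\eta\ell}$ as follows. Start from the partition $\{Q_0\}$. As long as the cubes with $\err(Q) > \eta$ fill more than a fraction $\eta$ of $Q_0$, split each of them into $2^d$ equal cubes. Let $\ba_\eta$ be the field equal to $\ba(Q)$ on each cube $Q$ of the final partition.

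\begin{theorem}[Adaptive cell problems]
\label{t.adaptive}
For every $\ba \in \Omega$, the procedure stops after at most $C(\Lambda,d)\,\eta^{-4}$ rounds. Moreover $\ba_\eta \in \Omega$, and
\[
\dd_\ell(\ba,\ba_\eta;V) \le C \eta^\alpha
\]
for $V = \Rd$ and for $V = U_r$ with $r \ge \ell$. The constants $\alpha > 0$ and $C$ depend only on $(\Lambda,d)$ and, in the second case, on $U$.
\end{theorem}

Used in the iteration, the field $\ba_\eta$ gives the contraction factor $C\eta^\alpha$; see \eqref{e.factor}. This is an adaptive method of the kind sought in \cite{AHKM}. However, its error is only a negative power of $\log(\ell/h)$, where $h$ is the size of the smallest cell. The next result shows that Theorem~\ref{t.main} needs a different mechanism.

\begin{proposition}[Limitations of cell problems]
\label{p.lower}
\leavevmode
\begin{enumerate}
\item[(i)] There is $c(\Lambda,d) > 0$ and, for each $n \ge 1$, a field $\ba \in \Omega$ with the following property. If $\bb = \ba(Q)$ on the cubes $Q$ of a partition of $\Rd$ into dyadic cubes with sides in $[2^{-n},1]$, then $\sup_{r \ge 1} \dd_1(\ba,\bb;U_r) \ge c/n$.
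\item[(ii)] Let $K \ge 1$ be an integer, and let $\Psi$ be any map from fields on $[-K,K]^d$ to positive definite symmetric matrices. There is $\ba \in \Omega$, periodic with integer period, such that $\ba$ and the field equal to $\Psi(\ba(z + \cdot))$ on $z + [0,1)^d$, $z \in \Z^d$, have different homogenized matrices.
\end{enumerate}
\end{proposition}

We briefly describe this mechanism. Every field is nearly homogenized on most cubes of some scale within a bounded range. On such cubes, solutions have essentially $d$ degrees of freedom, and a small inclusion can imitate any quadratic form in them. Now suppose that a coarse field has error $\eps$. This error is a quadratic form in the solution. By passing through $c|\log\eps|$ ranges of scales, we write it as a sum of responses of inclusions with small nonnegative weights, up to an error $\eps^{1+\kappa}$. We then round the weights to $0$ or $1$, and insert the selected inclusions, which are too sparse to interact much. The error drops from $\eps$ to $\eps^{1+\kappa}$, while the scale grows only by a power of $\eps^{-1}$. Repeating this step gives \eqref{e.main}.

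We do not track the exponent $\alpha$, which is small, and we make no claim about the practical efficiency of the correction step. We do not know the best exponent, nor whether one can take $\delta = 0$ in Theorem~\ref{t.main}.

\subsection{Previous works}

For the iteration of \cite{AHKM}, Gu \cite{Gu1} obtained an estimate which is uniform in the data and grows logarithmically with $r$. He also extended the method to percolation clusters \cite{Gu2}. These works rest on quantitative stochastic homogenization \cite{AS,AKM}. Recent results reach high contrast \cite{AKL} and infinitely many separated scales \cite{SXZ}, but still assume a random or periodic structure.

Without structure, one has the compactness theorem of Spagnolo \cite{Spa} and Murat and Tartar \cite{MT}. Together with the density of piecewise constant fields, it gives \eqref{e.L2} with an unspecified modulus in place of $Ch^\alpha$. We know of no earlier rate which is valid for all of $\Omega$.

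Computing a coefficient on each cell of a coarse grid is known as upscaling in the porous media literature \cite{Dur}, and was analyzed for periodic media in \cite{WEH}. Owhadi and Zhang \cite{OZ} upscale general fields by means of global harmonic coordinates, under a condition of Cordes type; see also \cite{DDO} for the planar case. The closest work to ours is that of Gallistl and Peterseim \cite{GP}. They compress an arbitrary field to a quasi-local integral kernel, and then to a piecewise constant tensor, whose accuracy is conditional on an a posteriori criterion. Effective coefficients can also be sought by optimization \cite{LLR}.

Another family of methods adapts the basis functions to the field; see for instance \cite{BL,MP,Owh,HMP}. These apply to all of $\Omega$, and their rates are much better than ours. Their coarse model, however, is a matrix and not a differential equation, and in the works just cited its number of entries per cell grows as the mesh is refined.

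Several ingredients of our proof are borrowed. The principle that near-additivity of cell energies forces homogenization is due to Armstrong and Smart \cite{AS}. We replace stationarity in it by an energy increment argument, as in the regularity lemmas of combinatorics. The superposition of dilute inclusions is the idea behind the Clausius--Mossotti formula; see \cite{DG}. The rounding uses the proof of the Shapley--Folkman lemma \cite{Starr}, together with the finite-dimensional approximation of local solutions from \cite{BH}.

\subsection{Organization of the paper}

Section~\ref{s.notation} fixes notation. We prove Theorem~\ref{t.adaptive} in Section~\ref{s.adaptive} and Theorem~\ref{t.main} in Section~\ref{s.main}. Section~\ref{s.applications} contains the two numerical applications, and Section~\ref{s.lower} the lower bounds. The classical facts that we use are stated in the appendix.

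\section{Notation}
\label{s.notation}

Constants $C$ and $c$ depend only on $(\delta,\Lambda,d)$, and also on $U$ in statements which involve $U$. In Section~\ref{s.adaptive} they do not depend on $\delta$. The letter $\gamma$ always denotes the Meyers exponent of Proposition~\ref{p.meyers}. Functions are real-valued. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2$ on the domain at hand, and $\|\cdot\|_\op$ for the operator norm. The norm of $H^{-1}(Q)$ is dual to the norm $\|\nabla \cdot\|_{L^2(Q)}$ on $H^1_0(Q)$. For a cube $Q$, we denote by $tQ$ the concentric cube dilated by $t$. We set $\square_z := z + [0,1)^d$.

On a domain $V$, with null Dirichlet condition, we define the resolvent and the Yosida approximation of $L_\ba$ by
\[
G_\ba^\ell := (1 + \ell^2 L_\ba)^{-1}, \qquad Y_\ba^\ell := \ell^{-2}(1 - G^\ell_\ba) = L_\ba G_\ba^\ell.
\]
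Testing the equations gives, for $f,g \in L^2(V)$,
\begin{gather}
\label{e.Y}
\langle f, Y^\ell_\ba f\rangle = \|G^\ell_\ba f\|_{\ba,\ell}^2 = \min_{v \in H^1_0(V)} \int_V \big( \ell^{-2}(f-v)^2 + \nabla v\cdot\ba\nabla v \big), \\
\label{e.diff}
\langle f, (Y^\ell_\ba - Y^\ell_\bb) g\rangle = \ell^{-2}\langle f, (G^\ell_\bb - G^\ell_\ba) g\rangle = \int_V \nabla G^\ell_\ba f\cdot(\ba-\bb)\nabla G^\ell_\bb g.
\end{gather}
Hence \eqref{e.def.d} is equivalent to
\begin{equation}
\label{e.d.Y}
|\langle f, (Y^\ell_\ba - Y^\ell_\bb) g\rangle| \le \dd_\ell(\ba,\bb;V)\, \langle f, Y^\ell_\ba f\rangle^{\frac12} \langle g, Y^\ell_\bb g\rangle^{\frac12}.
\end{equation}
For $V = \Rd$ we also use the resolvent distance
\begin{equation}
\label{e.def.D}
D_\ell(\ba,\bb) := \|G^\ell_\ba - G^\ell_\bb\|_\op \le \dd_\ell(\ba,\bb;\Rd).
\end{equation}
The quantities $\dd_\ell$, $D_\ell$, $\ba(Q)$ and $\err(Q)$ are unchanged when all lengths are rescaled by a common factor.

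\section{Proof of Theorem~\ref{t.adaptive}}
\label{s.adaptive}

We first show that every field is nearly homogenized at some scale. The subcubes of \emph{generation} $i$ of a dyadic cube $Q$ are its dyadic subcubes of side $2^{-i}\ell_Q$.

\begin{lemma}
\label{l.regularity}
Let $\ba \in \Omega$, $\eta \in (0,\frac12]$, and let $Q_0$ be a dyadic cube. There exists $i \le C\eta^{-4}$ such that at most a fraction $\eta$ of the subcubes $Q$ of generation $i$ have $\err(Q) > \eta$.
\end{lemma}

\begin{proof}
We have $p\cdot\ba(Q)p = \min_{\phi \in H^1_0(Q)} \fint_Q (p+\nabla\phi)\cdot\ba(p+\nabla\phi)$, the matrix $\ba(Q)$ is symmetric, and $I \le \ba(Q) \le \Lambda I$. Fix $k \ge 1$. Let $\mathrm{avg}$ denote the average over the subcubes $Q'$ of $Q$ of generation $k$. Using the Frobenius norm, set
\begin{align*}
\Delta(Q) &:= \mathrm{avg}\, |\ba(Q')|^2 - |\ba(Q)|^2 \\
&= \mathrm{avg}\, |\ba(Q') - \ba(Q)|^2 + 2 \operatorname{tr}\big( \ba(Q) M \big), \qquad M := \mathrm{avg}\,\ba(Q') - \ba(Q).
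\end{align*}
We claim that $\Delta(Q) \ge 0$ and
\begin{equation}
\label{e.err.Delta}
\err(Q) \le C\big(2^{-k} + \Delta(Q)^{\frac12}\big).
\end{equation}
We may assume that $\ell_Q = 1$. Let $\phi_i' := \sum_{Q'} \phi_{Q',i} \in H^1_0(Q)$. By the equation for $\phi_{Q,i}$,
\[
M_{ij} = \int_Q \nabla(\phi'_i - \phi_{Q,i})\cdot\ba\nabla(\phi'_j - \phi_{Q,j}).
\]
Thus $M \ge 0$, and since $\ba(Q) \ge I$,
\[
\mathrm{avg}\, |\ba(Q') - \ba(Q)|^2 + 2\sum_i \|\nabla(\phi_i' - \phi_{Q,i})\|_{L^2(Q)}^2 \le \Delta(Q).
\]
The Poincar\'e inequality in each $Q'$ gives $\|\phi_i'\|_{L^2(Q)} \le C2^{-k}$, so $\|\phi_{Q,i}\|_{L^2(Q)}$ is bounded by the right side of \eqref{e.err.Delta}. Next,
\[
\bg_{Q,i} = \ba\nabla(\phi_{Q,i} - \phi_i') + \sum_{Q'} (\ba(Q') - \ba(Q))e_i \1_{Q'} + \sum_{Q'} \bg_{Q',i}\1_{Q'}.
\]
The first two terms are at most $C\Delta(Q)^{1/2}$ in $L^2(Q)$. The last one is bounded in $L^2(Q)$ and has mean zero on each $Q'$, so it is at most $C2^{-k}$ in $H^{-1}(Q)$. This proves \eqref{e.err.Delta}.

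Choose $k \le C|\log\eta|$ such that $\err(Q) > \eta$ implies $\Delta(Q) \ge c\eta^2$. The averages of $\Delta$ over the generations $0, k, \ldots, (n-1)k$ of $Q_0$ form a telescoping sum, which is at most $d\Lambda^2$. For some $n \le C\eta^{-3}$, one of them is therefore at most $c\eta^3$. We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.adaptive}]
After $i$ rounds, all cubes of the partition with $\err(Q) > \eta$ are of generation $i$. The bound on the number of rounds thus follows from Lemma~\ref{l.regularity}, whose proof also shows that $\bb := \ba_\eta$ belongs to $\Omega$.

Let $\|u\|_{\ba,\ell} = \|v\|_{\bb,\ell} = 1$ and $\rho := \eta^{1/(d+4)}$. Call a cube $Q$ of the final partition \emph{good} if $Q \subseteq V$ and $\err(Q) \le \eta$. For a good cube, let $\chi_Q \in C_c^\infty(Q;[0,1])$ be a standard cutoff, equal to $1$ at distance more than $\rho\ell_Q$ from $\partial Q$. Let $v_Q \in v + H^1_0(Q)$ be harmonic for the constant matrix $\ba(Q)$. Summing over good cubes, we write
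\[
\nabla v = \sum_Q \chi_Q \nabla v_Q + \sum_Q \chi_Q\nabla(v - v_Q) + \Big(1 - \sum_Q \chi_Q\Big)\nabla v.
\]
The second term has norm at most $C\eta$, because $\|\nabla(v-v_Q)\|_{L^2(Q)} \le C\ell_Q\|L_\bb v\|_{L^2(Q)}$ and $\ell_Q \le \eta\ell$. The third is supported in a subset of $V$ which fills at most a fraction $C\rho$ of each cube of $\Q_\ell$. By \eqref{e.meyers.global}, its norm is at most $C\rho^\gamma$.

For the first term, fix a good cube, rescale so that $\ell_Q = 1$, and subtract from $u$ its mean over $Q$. Let $\psi := \chi_Q\nabla v_Q$. Interior regularity gives $\|\psi\|_{W^{2,\infty}} \le C\rho^{-2-d/2}\|\nabla v\|_{L^2(Q)}$. We have $(\ba - \ba(Q))e_i = \bg_{Q,i} - \ba\nabla\phi_{Q,i}$ and $\nabla\cdot\bg_{Q,i} = 0$. Integrating by parts,
\[
\int_Q \nabla u\cdot(\ba - \ba(Q))\psi = \sum_{i=1}^d \int_Q \big( {-u}\,\bg_{Q,i}\cdot\nabla\psi_i + \phi_{Q,i}\nabla\psi_i\cdot\ba\nabla u - \phi_{Q,i}\,\psi_i\, L_\ba u \big).
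\]
In the original variables, this is bounded in absolute value by
\[
C\eta\rho^{-2-\frac d2}\,\|\nabla v\|_{L^2(Q)}\big( \|\nabla u\|_{L^2(Q)} + \ell_Q\|L_\ba u\|_{L^2(Q)} \big).
\]
Summing over $Q$, we obtain $\dd_\ell(\ba,\bb;V) \le C(\eta^{1/2} + \rho^\gamma)$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}
\label{s.main}

Until the last proof of this section, we work on $V = \Rd$ with $\ba \in \Omega$ and $\bb \in \Omega_\delta$. The main step is the following improvement of the error.

\begin{proposition}[Superlinear improvement]
\label{p.improve}
There exist $\eps_0 \in (0,\frac12)$, $\kappa > 0$ and $A < \infty$, depending only on $(\delta,\Lambda,d)$, such that the following holds. If $D_1(\ba,\bb) \le \eps \le \eps_0$, then there are a field $\bb' \in \Omega_\delta$ and a dyadic $R \in [1,\eps^{-A}]$ such that
\[
D_R(\ba,\bb') \le \eps^{1+\kappa}.
\]
The field $\bb'$ is obtained by replacing $\bb$ with constant matrices on a family of disjoint dyadic cubes of side at least $1$.
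\end{proposition}

We begin by splitting the error into local pieces. We set
\[
\E := Y^1_\ba - Y^1_\bb = G^1_\bb - G^1_\ba, \qquad \osc_y(u) := \inf_{t \in \R}\|u - t\|_{L^2(3\square_y)} \quad (y \in \Z^d).
\]
By the Poincar\'e inequality and the variational formula in \eqref{e.Y},
\begin{equation}
\label{e.osc}
\osc_y(u) \le C\|\nabla u\|_{L^2(3\square_y)}, \qquad \sum_y \osc_y(u)^2 \le C\langle u, Y^1_\bb u\rangle.
\end{equation}

\begin{lemma}
\label{l.local}
For every dyadic $s \ge 1$, there are quadratic forms $\E_P$ on $L^2(3P)$, $P \in \Q_s$, such that for every $u \in L^2(\Rd)$,
\begin{gather}
\label{e.local.1}
|\E_P(u)| \le Cs^{2d+1}\,\|\1_P\E\|_\op \sum_{y\,:\,3\square_y \subseteq 3P} \osc_y(u)^2, \\
\label{e.local.2}
\Big|\langle u,\E u\rangle - \sum_{P}\E_P(u)\Big| \le Ce^{-cs}\sum_y \osc_y(u)^2.
\end{gather}
\end{lemma}

\begin{proof}
Let $\1_z$ be the indicator function of $\square_z$, let $u_z$ be the mean of $u$ over $\square_z$, and set $\tilde u_z := (u-u_z)\1_z$. By Proposition~\ref{p.decay}, the norm $e_{zz'}$ of $\E$ from $L^2(\square_{z'})$ to $L^2(\square_z)$ is at most $Ce^{-c|z-z'|}$, and $\sum_{z'}\langle g,\E\1_{z'}\rangle = 0$ for every compactly supported $g \in L^2$. Since $\E$ is symmetric, we deduce that $\langle u,\E u\rangle = \sum_{z,z'}\E_{zz'}(u)$, where
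\[
\E_{zz'}(u) := \langle \tilde u_z,\E\tilde u_{z'}\rangle + 2(u_{z'} - u_z)\langle \tilde u_z,\E\1_{z'}\rangle - \tfrac12 (u_{z'} - u_z)^2\langle \1_z,\E\1_{z'}\rangle.
\]
Let $k := |z-z'|_\infty$. Joining $z$ to $z'$ by a shortest lattice path, we find
\[
|\E_{zz'}(u)| \le C(1+k)\, e_{zz'} \sum_{|y-z|_\infty \le k}\osc_y(u)^2.
\]
We define $\E_P$ as the sum of the $\E_{zz'}$ with $z \in P$ and $k < s$. This gives \eqref{e.local.1}, and the decay of $e_{zz'}$ gives \eqref{e.local.2}.
\end{proof}

From now on, to each small $\eps > 0$ we associate the dyadic number $s$ and the number $\teps$ defined by
\begin{equation}
\label{e.def.s}
|\log\eps|^2 \le s < 2|\log\eps|^2, \qquad \teps := s^{2d+1}\eps.
\end{equation}
Note that $e^{-cs} \le C\eps^2$. The next lemma says that the error on every larger scale is linear in $\E$, up to a quadratic remainder.

\begin{lemma}
\label{l.linearize}
Let $\eps$ be small enough and $D_1(\ba,\bb) \le \eps$. Then $D_R(\ba,\bb) \le C\teps$ for every dyadic $R \ge 1$. Moreover, if $R \ge 2$, $\|f\| = 1$ and $u := R\,G^R_\bb f$, then $\|u\|_{\bb,R} \le 1$ and
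\begin{equation}
\label{e.linearize}
\big| \langle f,(G^R_\bb - G^R_\ba)f\rangle - \langle u,\E u\rangle \big| \le C(\teps^2 + R^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $R \ge 2$. The bound on $u$ follows from \eqref{e.Y}. Lemma~\ref{l.local} and \eqref{e.osc} give
\begin{equation}
\label{e.form.bound}
-C\teps\, Y^1_\bb \le \E \le C\teps\, Y^1_\bb.
\end{equation}
By the functional calculus,
\[
J_\bb := \big(1 + (R^2-1)Y^1_\bb\big)^{-1} = R^{-2} + (1 - R^{-2})\,G^R_\bb,
\]
and likewise for $\ba$. By \eqref{e.form.bound}, the operator $X := (R^2-1)J_\bb^{1/2}\E J_\bb^{1/2}$ has norm at most $C\teps$. Since $J_\ba = J_\bb^{1/2}(1+X)^{-1}J_\bb^{1/2}$, we get $D_R(\ba,\bb) \le C\teps$ and
\[
\|G^R_\bb - G^R_\ba - R^2 J_\bb\E J_\bb\|_\op \le C\teps^2.
\]
Finally, $RJ_\bb f - u = R^{-1}(f - G^R_\bb f)$ has norm at most $R^{-1}$. Using $Y^1_\bb \le 1$, $\langle u,Y^1_\bb u\rangle \le 1$ and \eqref{e.form.bound}, we obtain \eqref{e.linearize}.
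\end{proof}

We now introduce the modifications of $\bb$ which will cancel the error. An \emph{inclusion} is a dyadic cube $S$ together with a symmetric matrix $\bm_S$ such that $(1-\delta)I \le \bm_S \le (\Lambda+\delta)I$. We denote it simply by $S$, and we set $\bb_S := \bb + (\bm_S - \bb)\1_S$. For $u \in H^1(S)$, let $w_S$ be the solution with $\nabla w_S \in L^2(\Rd)$ of
\[
L_{\bb_S} w_S = \nabla\cdot\big((\bb_S - \bb)\nabla u\big) \quad \text{in } \Rd.
\]
The \emph{response} of the inclusion is the quadratic form
\[
T_S(u) := \int_S \nabla u\cdot(\bm_S - \bb)(\nabla u + \nabla w_S).
\]
The energy estimate gives
\begin{equation}
\label{e.T.bound}
\|\nabla w_S\|_{L^2(\Rd)} \le C\|\nabla u\|_{L^2(S)}, \qquad |T_S(u)| \le C\|\nabla u\|^2_{L^2(S)}.
\end{equation}

Let $\A(Q)$ be the space of $u \in H^1(Q)$ with $L_\bb u = 0$ in the interior of $Q$. On a nearly homogenized cube, inclusions can imitate arbitrary forms on this space.

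\begin{lemma}
\label{l.imitate}
For each $\theta \in (0,\frac14)$, there exist $\mu,\eta > 0$ and $j \in \mathbb N$ with $2^{-j} \le \theta/2$, depending only on $(\theta,\delta,\Lambda,d)$, such that the following holds. Let $Q$ be a dyadic cube with
\[
\err(Q) \le \eta \quad\text{and}\quad D_{\ell_Q}(\ba,\bb) \le \eta,
\]
where $\err(Q)$ refers to the field $\ba$. Let $S$ range over the subcubes of $Q$ of generation $j$ with $\dist(S,\partial Q) \ge \theta\ell_Q$. For each $S$, let $\mathcal F_S$ be a quadratic form on $\A(3S)$ with $|\mathcal F_S(u)| \le \|\nabla u\|^2_{L^2(3S)}$. Then there are inclusions on the cubes $S$ such that
\begin{equation}
\label{e.imitate}
\sum_S \big|\mathcal F_S(u) - \mu^{-1}T_S(u)\big| \le \theta\|\nabla u\|^2_{L^2(Q)} \qquad \text{for every } u \in \A(Q).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Q$ is the unit cube. For $p \in \Rd$, let $v_p \in \A(Q)$ have boundary values $p\cdot x$. We define symmetric matrices $M_S$ and $\bm_S$ by
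\[
p\cdot M_S p := |S|^{-1}\mathcal F_S(v_p), \qquad \bm_S := \ba(Q) + \mu M_S.
\]
The parameters $\mu \le \delta/(3^{d+1}\Lambda)$ and $j$ will be fixed in Step~4, in terms of $(\theta,\delta,\Lambda,d)$ only. Suppose that this choice fails for each $\eta = 1/n$. We index the corresponding objects by $n$, and pass to subsequences without further mention.

\smallskip
\emph{Step 1.} We identify the limiting coefficients. By Proposition~\ref{p.H}, the fields $\ba_n$ and $\bb_n$ have $H$-limits $\ba_\infty$ and $\bb_\infty$ on $\Rd$. Their resolvents coincide because $D_1(\ba_n,\bb_n) \to 0$, so $\ba_\infty = \bb_\infty$. Let $\bm := \lim \ba_n(Q)$. Since $\err_n(Q) \to 0$, the $\ba_n$-harmonic functions $x_i + \phi_{n,Q,i}$ converge weakly to $x_i$, and their fluxes converge weakly to $\bm e_i$. Hence $\ba_\infty = \bb_\infty = \bm$ in $Q$.

In particular $v_{n,p} \rightharpoonup p\cdot x$ in $H^1(Q)$. The convergence of energy densities, with $\bb_n \ge \frac12 I$, shows that if $\bb_n$-harmonic functions $v_n$ converge weakly to $v$ in $H^1(Q)$, then
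\begin{equation}
\label{e.energy.limit}
\limsup_{n \to \infty}\|\nabla v_n\|^2_{L^2(3S)} \le 2\Lambda\|\nabla v\|^2_{L^2(3S)}.
\end{equation}
Thus, for large $n$, the matrices $M_{n,S}$ have operator norm at most $3^{d+1}\Lambda$, and the $\bm_{n,S}$ do define inclusions. Consequently \eqref{e.imitate} fails for some $\bb_n$-harmonic $u_n$, which we normalize to have mean zero and $\|\nabla u_n\|_{L^2(Q)} = 1$.

We may assume that $M_{n,S} \to M_S$ and $u_n \rightharpoonup u$. The limit $u$ is harmonic for the constant matrix $\bm$, so $|\nabla u| + |\nabla^2 u| \le C_\theta$ on all the cubes $3S$.

\smallskip
\emph{Step 2.} We pass to the limit in the forms. Let $p$ be the value of $\nabla u$ at the center of $S$. By polarization,
\[
|\mathcal F_{n,S}(u_n) - \mathcal F_{n,S}(v_{n,p})| \le \|\nabla(u_n - v_{n,p})\|_{L^2(3S)}\|\nabla(u_n + v_{n,p})\|_{L^2(3S)}.
\]
We apply \eqref{e.energy.limit} to both factors, and use that $|\nabla u - p| \le C_\theta 2^{-j}$ on $3S$. This gives
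\begin{equation}
\label{e.limit.F}
\limsup_{n\to\infty}\Big|\mathcal F_{n,S}(u_n) - \int_S \nabla u\cdot M_S\nabla u\Big| \le C_\theta 2^{-j}|S|.
\end{equation}

\smallskip
\emph{Step 3.} We pass to the limit in the responses. Fix $S$. By locality, $\bb_{n,S}$ has the $H$-limit $\bb_{\infty,S} := \bb_\infty + \mu M_S\1_S$. Let $\nabla w$ be the weak limit of $\nabla w_{n,S}$ in $L^2(\Rd)$. The function $u_n' := u_n + w_{n,S}$ is $\bb_{n,S}$-harmonic in $Q$, and $w_{n,S}$ is $\bb_{n,S}$-harmonic outside $\overline S$. Both equations pass to the limit, so
\[
L_{\bb_{\infty,S}} w = \nabla\cdot(\mu M_S\1_S\nabla u) \quad\text{in } \Rd.
\]
Hence $\|\nabla w\| \le C\mu\|\nabla u\|_{L^2(S)}$. Let $\chi \in C^\infty_c(Q)$ be equal to $1$ on $S$. By Proposition~\ref{p.H}(ii),
\[
T_{n,S}(u_n) = \int_Q \chi\,\big(\nabla u_n\cdot\bb_{n,S}\nabla u_n' - \nabla u_n'\cdot\bb_n\nabla u_n\big) \longrightarrow \mu\int_S \nabla u\cdot M_S(\nabla u + \nabla w).
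\]

\smallskip
\emph{Step 4.} Combining this with \eqref{e.limit.F} and summing over $S$, we get
\[
\theta \le \limsup_{n\to\infty}\sum_S\big|\mathcal F_{n,S}(u_n) - \mu^{-1}T_{n,S}(u_n)\big| \le C_\theta 2^{-j} + C\mu.
\]
This is a contradiction if $j$ is large enough and $\mu$ is small enough.
\end{proof}

We say that quadratic forms $\mathcal F_P$ on $H^1(3P)$, $P \in \Q_\ell$, form a \emph{family of size $\sigma$ at scale $\ell$} if
\[
|\mathcal F_P(u)| \le \sigma\|\nabla u\|^2_{L^2(3P)} \qquad\text{for every } P \in \Q_\ell \text{ and } u \in \A(3P).
\]
By combining Lemmas~\ref{l.regularity} and~\ref{l.imitate}, we can halve the size of any family, at the price of a bounded change of scale.

\begin{lemma}
\label{l.halve}
There exist $\eta_0 > 0$, $C_0 < \infty$ and a dyadic $K \ge 2$, depending only on $(\delta,\Lambda,d)$, such that the following holds. Let $(\mathcal F_P)$ be a family of size $\sigma > 0$ at scale $\ell$, and assume that $D_R(\ba,\bb) \le \eta_0$ for all dyadic $R \ge \ell$. Then there are disjoint inclusions $S$, with sides in $[\ell,K\ell]$, such that
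\[
\mathcal F'_{Q_0} := \sum_{P \subseteq Q_0}\mathcal F_P - C_0\sigma\sum_{S \subseteq Q_0}T_S \qquad (Q_0 \in \Q_{K\ell})
\]
is a family of size $\sigma/2$ at scale $K\ell$.
\end{lemma}

\begin{proof}
Let $\theta$ be small, let $\mu,\eta,j$ be given by Lemma~\ref{l.imitate}, and set $\eta_0 := \min(\eta,\theta)$. Let the integer $m$ bound the generation in Lemma~\ref{l.regularity} for the tolerance $\eta_0$. We take $K := 2^{m+j}$ and $C_0 := 3^d/\mu$.

Fix $Q_0 \in \Q_{K\ell}$ and consider the generation given by Lemma~\ref{l.regularity}. In each cube $Q$ of this generation with $\err(Q) \le \eta_0$, the subcubes $S$ of Lemma~\ref{l.imitate} have side at least $\ell$. We apply that lemma to the forms $(3^d\sigma)^{-1}\sum_{P \subseteq S}\mathcal F_P$, and so obtain our inclusions.

The cubes $P \subseteq Q_0$ which lie in no inclusion have total volume at most $C\theta|Q_0|$. The union $Z \subseteq 2Q_0$ of the corresponding cubes $3P$ satisfies the same bound. For $u \in \A(3Q_0)$, the estimates \eqref{e.imitate} and \eqref{e.meyers.local} give
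\[
|\mathcal F'_{Q_0}(u)| \le 3^d\sigma\big(\theta\|\nabla u\|^2_{L^2(Q_0)} + \|\nabla u\|^2_{L^2(Z)}\big) \le C\sigma(\theta + \theta^{2\gamma})\|\nabla u\|^2_{L^2(3Q_0)}.
\]
The constant $C$ does not depend on $\theta$, and we choose $\theta$ so that $C(\theta + \theta^{2\gamma}) \le \frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.improve}]
Recall $s$ and $\teps$ from \eqref{e.def.s}. Let $n$ be the largest integer such that $s_1 := K^n s \le \eps^{-1/(8d)}$. Let $s_2$, $s_3$, $s_4$ and $R$ be the largest dyadic numbers not exceeding
\[
\eps^{-\frac1{4d}}, \qquad \eps^{-\frac1{2d}}, \qquad \eps^{2-A}, \qquad \eps^{-A},
\]
respectively. The constant $A$ will be chosen in Step~3, and $\eps_0$ is chosen last.

Let $\|f\| = 1$ and $u := R\,G^R_\bb f$. The field $\bb'$ will not depend on $f$. We will use the following observation twice. Suppose that $(\mathcal F_P)$ is a family of size $\sigma$ at a scale $\ell \le R$, and that $|\mathcal F_P(v)| \le C\|\nabla v\|^2_{L^2(3P)}$ for all $v \in H^1(3P)$. Then
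\begin{equation}
\label{e.replace}
\sum_P |\mathcal F_P(u)| \le C(\sigma + \ell/R).
\end{equation}
Indeed, the function $u_P \in \A(3P)$ with the same boundary values as $u$ satisfies $\|\nabla(u - u_P)\|_{L^2(3P)} \le C\ell\|L_\bb u\|_{L^2(3P)}$, and $\|L_\bb u\| \le R^{-1}$.

\smallskip
\emph{Step 1.} We write the error as a weighted sum of responses. By Lemma~\ref{l.local} and \eqref{e.osc}, we have $|\E_P(v)| \le C\teps\|\nabla v\|^2_{L^2(3P)}$ for all $v \in H^1(3P)$. By Lemma~\ref{l.linearize}, the assumption of Lemma~\ref{l.halve} holds at all dyadic scales $\ell \ge 1$. We apply that lemma $n$ times, starting from $(\E_P)$.

We obtain a collection of inclusions $S$, possibly overlapping, with sides in $[s,s_1]$. They come with weights $p_S \ge 0$, which are halved at each application, so that
\begin{equation}
\label{e.weights}
\sum_S p_S\1_S \le C\teps.
\end{equation}
The remaining family has size $C2^{-n}\teps \le C\eps^c\teps$ at scale $s_1$. By \eqref{e.T.bound} and \eqref{e.weights}, it satisfies the additional assumption of \eqref{e.replace}. Together with \eqref{e.local.2}, this yields
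\begin{equation}
\label{e.step1}
\Big|\langle u,\E u\rangle - \sum_S p_S T_S(u)\Big| \le C\eps^{1+c}.
\end{equation}

\smallskip
\emph{Step 2.} We group the inclusions. We call the cubes of $\Q_{s_3}$ \emph{blocks}, and discard every inclusion which is at distance less than $s_2$ from the boundary of its block. By \eqref{e.T.bound}, \eqref{e.weights} and \eqref{e.meyers.global}, this changes the sum in \eqref{e.step1} by at most $C\teps(s_2/s_3)^{2\gamma}$. Hence \eqref{e.step1} remains true. Since $|S| \ge 1$, each block $B$ satisfies
\[
\sum_{S \subseteq B} p_S \le C\teps s_3^d \le 1.
\]
In other words, $(p_S)_{S \subseteq B}$ belongs to the simplex $\Sigma_B := \{\xi \ge 0 : \sum_{S \subseteq B}\xi_S \le 1\}$. A vertex of $\Sigma_B$ selects at most one inclusion in $B$.

\smallskip
\emph{Step 3.} We round the weights. We show that there is a set $\mathcal S$ of inclusions, at most one in each block and independent of $f$, such that
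\begin{equation}
\label{e.step3}
\Big|\sum_S p_S T_S(u) - \sum_{S \in \mathcal S}T_S(u)\Big| \le C\eps^2, \qquad \sum_{S \in \mathcal S}\|\nabla u\|^2_{L^2(S)} \le C\teps.
\end{equation}

Fix $Q \in \Q_{s_4}$ and divide $3Q$ into $\lceil\eps^{-2}\rceil^d$ equal cubes. If $v \in \A(3Q)$ has the same mean on all of them, then the Caccioppoli and Poincar\'e inequalities give
\begin{equation}
\label{e.low.rank}
\|\nabla v\|_{L^2(Q)} \le C\eps^2\|\nabla v\|_{L^2(3Q)}.
\end{equation}
Let $X$ be the orthogonal complement of these functions in $\A(3Q)/\R$, for the norm $\|\nabla\cdot\|_{L^2(3Q)}$. Its dimension is at most $C\eps^{-2d}$.

Write $N_S(v) := \|\nabla v\|^2_{L^2(S)}$. Consider the set of $\xi \in \prod_{B \subseteq Q}\Sigma_B$ for which the two forms
\begin{equation}
\label{e.two.forms}
\sum_{S \subseteq Q}(p_S - \xi_S)T_S \qquad\text{and}\qquad \sum_{S \subseteq Q}(p_S - \xi_S)N_S
\end{equation}
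vanish on $X$. This is a compact polytope which contains $p$, and it is cut out of the product by $q \le C\eps^{-4d}$ affine equations. Let $\xi$ be one of its extreme points. Both forms in \eqref{e.two.forms} are bounded by $C\|\nabla v\|^2_{L^2(Q)}$ on $H^1(3Q)$. By \eqref{e.low.rank}, they are therefore bounded by $C\eps^2\|\nabla v\|^2_{L^2(3Q)}$ on $\A(3Q)$.

There are at most $q$ blocks $B$ for which the component of $\xi$ is not a vertex of $\Sigma_B$. Indeed, each such component can be moved both ways along a segment in $\Sigma_B$. With $q+1$ of them, some nonzero combination of these motions would preserve the $q$ equations, contradicting extremality.

We replace $\xi$ by zero in these exceptional blocks. By \eqref{e.meyers.local}, this changes the forms \eqref{e.two.forms} on $\A(3Q)$ by at most
\[
C\big(q\,s_3^d/s_4^d\big)^{2\gamma}\|\nabla v\|^2_{L^2(3Q)}.
\]
We fix $A(\Lambda,d)$ so large that this is at most $C\eps^2\|\nabla v\|^2_{L^2(3Q)}$.

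We do this for every $Q$, and set $\mathcal S := \{S : \xi_S = 1\}$. The forms \eqref{e.two.forms} now give two families of size $C\eps^2$ at scale $s_4$, and $s_4/R \le 2\eps^2$. Hence \eqref{e.step3} follows from \eqref{e.replace} and \eqref{e.weights}.

\smallskip
\emph{Step 4.} We insert the inclusions and bound their interaction. Let $\bb'$ be equal to $\bm_S$ on each $S \in \mathcal S$, and to $\bb$ elsewhere. The function $w := R\,G^R_{\bb'}f - u$ solves
\[
(R^{-2} + L_{\bb'})w = \nabla\cdot\big((\bb' - \bb)\nabla u\big).
\]
By the energy estimate, \eqref{e.T.bound} and \eqref{e.step3},
\begin{equation}
\label{e.w.bound}
R^{-2}\|w\|^2 + \|\nabla w\|^2 + \sum_{S \in \mathcal S}\|\nabla w_S\|^2 \le C\teps.
\end{equation}
By \eqref{e.diff} and the definition of $T_S$,
\begin{equation}
\label{e.interaction}
\langle f,(G^R_\bb - G^R_{\bb'})f\rangle - \sum_{S \in \mathcal S}T_S(u) = \sum_{S \in \mathcal S}\int_S \nabla u\cdot(\bm_S - \bb)\nabla(w - w_S).
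\end{equation}
In the block $B$ containing $S$ we have $\bb' = \bb_S$, so $L_{\bb_S}(w - w_S) = -R^{-2}w$ there. We apply \eqref{e.meyers.local} in the cube of side $s_2/2$ concentric with $S$, whose triple lies in $B$. This gives
\[
\|\nabla(w - w_S)\|_{L^2(S)} \le C\Big(\frac{s_1}{s_2}\Big)^{\gamma}\big(\|\nabla w\|_{L^2(B)} + \|\nabla w_S\| + R^{-1}\|w\|_{L^2(B)}\big).
\]
By the Cauchy--Schwarz inequality, \eqref{e.step3} and \eqref{e.w.bound}, the right side of \eqref{e.interaction} is at most $C(s_1/s_2)^\gamma\teps \le C\eps^{1+c}$ in absolute value.

Combining this with \eqref{e.linearize}, \eqref{e.step1} and \eqref{e.step3}, we obtain
\[
|\langle f,(G^R_{\bb'} - G^R_\ba)f\rangle| \le C\eps^{1+c}.
\]
The operator is self-adjoint and $f$ is an arbitrary unit vector. The proposition follows with $\kappa := c/2$ and $\eps_0$ small enough.
\end{proof}

We can now prove the main result.

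\begin{proof}[Proof of Theorem~\ref{t.main}]
\emph{Step 1.} We show that there is $\alpha_0(\delta,\Lambda,d) > 0$ such that, for every $\ba \in \Omega$ and dyadic $h \le \ell$, some $\bb \in \Omega_\delta$ is constant on the cubes of $\Q_h$ and satisfies
\begin{equation}
\label{e.whole.space}
D_\ell(\ba,\bb) \le C(h/\ell)^{\alpha_0}.
\end{equation}
By scaling we take $h = 1$. Theorem~\ref{t.adaptive} and \eqref{e.def.D} give a dyadic $\ell_0 \in [1,C]$ and a field $\bb_0 \in \Omega$, constant on the cubes of $\Q_1$, with $D_{\ell_0}(\ba,\bb_0) \le \eps_0$.

Set $\eps_k := \eps_0^{(1+\kappa)^k}$. We apply Proposition~\ref{p.improve} repeatedly, rescaling each time. We get fields $\bb_k \in \Omega_\delta$, still constant on the cubes of $\Q_1$, and dyadic scales $\ell_k$ such that
\[
D_{\ell_k}(\ba,\bb_k) \le \eps_k, \qquad 1 \le \ell_k \le \ell_0\prod_{i<k}\eps_i^{-A} \le \ell_0\,\eps_k^{-A/\kappa}.
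\]
If $\ell < \ell_0\eps_0^{-A/\kappa}$, then \eqref{e.whole.space} is trivial. Otherwise, take the largest $k$ such that $\ell_0\eps_k^{-A/\kappa} \le \ell$. Then $\eps_k \le C\ell^{-\kappa/(A(1+\kappa))}$, and Lemma~\ref{l.linearize} gives $D_\ell(\ba,\bb_k) \le C\eps_k^{1/2}$. This proves \eqref{e.whole.space}.

\smallskip
\emph{Step 2.} We define $\ab$. We may assume that $\ell/h$ exceeds a large constant depending on $(\delta,\Lambda,d)$, since otherwise $\ab = I$ will do. By scaling we may also assume that $1 \le h\ell \le 2$. For $B \in \Q_\ell$, let $\ba_B$ be equal to $\ba$ in $B$ and to $I$ elsewhere. Step~1 gives $\bb_B \in \Omega_\delta$, constant on the cubes of $\Q_h$, with
\[
D_1(\ba_B,\bb_B) \le \eps := Ch^{\alpha_0}.
\]
We set $\ab := \bb_B$ on $B$. Properties (i) and (ii) are then clear.

Let $u,v \in H^1_0(U_r)$ satisfy $\|u\|_{\ba,\ell} = \|v\|_{\ab,\ell} = 1$, with norms taken on $U_r$, and extend them by zero. In the next two steps, the operators $G^1$ and $Y^1$ act on the whole space. We have
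\begin{multline}
\label{e.three.terms}
\int\nabla u\cdot(\ba - \ab)\nabla v = \langle u,(Y^1_\ba - Y^1_\ab)v\rangle \\
+ \int\nabla(u - G^1_\ba u)\cdot\ba\nabla v - \int\nabla u\cdot\ab\nabla(v - G^1_\ab v).
\end{multline}

\smallskip
\emph{Step 3.} We bound the first term on the right of \eqref{e.three.terms}. Let $\E := Y^1_\ba - Y^1_\ab$, and let $s$ and $\teps$ be as in \eqref{e.def.s}. If $P \in \Q_s$ and $3P$ lies in a single cube $B \in \Q_\ell$, then \eqref{e.diff} and Proposition~\ref{p.decay} give
\[
\|\1_P(G^1_\ba - G^1_{\ba_B})\|_\op + \|\1_P(G^1_\ab - G^1_{\bb_B})\|_\op \le Ce^{-cs}.
\]
Hence $\|\1_P\E\|_\op \le C\eps$. For the other cubes $P$, we use $\|\E\|_\op \le 1$. The union $Z$ of their triples fills at most a fraction $Cs/\ell$ of each cube of $\Q_\ell$. Lemma~\ref{l.local} gives, for all $g \in H^1(\Rd)$,
\[
|\langle g,\E g\rangle| \le C\teps\|\nabla g\|^2 + Cs^{2d+1}\|\nabla g\|^2_{L^2(Z)}.
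\]
By polarization and \eqref{e.meyers.global},
\[
|\langle u,\E v\rangle| \le C\teps + Cs^{2d+1}(s/\ell)^{2\gamma} \le C\ell^{-c}.
\]

\smallskip
\emph{Step 4.} We bound the other two terms. The function $g := u - G^1_\ba u$ satisfies
\[
\int_{\Rd}\big(g^2 + \nabla g\cdot\ba\nabla g\big) = \int_{U_r}\nabla g\cdot\ba\nabla u.
\]
Let $\chi := \min(1,\dist(\cdot,\Rd\setminus U_r))$. On the right side we write $g = \chi g + (1-\chi)g$, and test the equation of $u$ with $\chi g \in H^1_0(U_r)$. We obtain
\[
\|\nabla g\| \le C\|L_\ba u\|_{L^2(U_r)} + C\|\nabla u\|_{L^2(U_r\cap\{\chi<1\})} \le C(\ell^{-1} + \ell^{-\gamma}).
\]
In the last inequality we used \eqref{e.meyers.global}: since $U$ is Lipschitz and $r \ge \ell$, the set $U_r\cap\{\chi < 1\}$ fills at most a fraction $C/\ell$ of each cube of $\Q_\ell$. The same argument applies to $v - G^1_\ab v$. Since $\ell/h \le \ell^2$, this proves \eqref{e.main}.

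Finally, let $u$ and $\bar u$ be as in \eqref{e.L2}, and let $v \in H^1_0(U)$ solve $L_\ab v = u - \bar u$. Then
\[
\|u - \bar u\|^2 = \int_U\nabla u\cdot(\ab - \ba)\nabla v \le Ch^\alpha\|f\|\,\|u - \bar u\|. \qedhere
\]
\end{proof}

\section{Proofs of Theorem~\ref{t.contract} and Corollary~\ref{c.fem}}
\label{s.applications}

\begin{proof}[Proof of Theorem~\ref{t.contract}]
It suffices to show that, for any coarse field $\ab \in \Omega_{1/2}$,
\begin{equation}
\label{e.factor}
\|\nabla(\hat v - u)\| \le 2\Lambda\,\dd_\ell(\ba,\ab;U_r)\,\|\nabla(v-u)\|.
\end{equation}
We work on $U_r$ and drop the superscript $\ell$. Let $e := u - v$ and $y := e - u_0 - \bar u$. The three equations of the iteration say that
\[
u_0 = e - G_\ba e, \qquad \bar u = G_\ab(u_0 + \bar u), \qquad \tilde u = G_\ba(u_0 + \bar u).
\]
Hence $u - \hat v = G_\ba y$. Moreover $Y_\ab(u_0 + \bar u) = \lambda^2 u_0 = Y_\ba e$, that is, $Y_\ab y = (Y_\ab - Y_\ba)e$. We pair this with $y$ and use \eqref{e.d.Y} to get
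\[
\langle y,Y_\ab y\rangle \le \dd_\ell(\ba,\ab;U_r)^2\,\langle e,Y_\ba e\rangle.
\]
Since $\ba \le 2\Lambda\ab$, the identities in \eqref{e.Y} give
\[
\|\nabla G_\ba y\|^2 \le \langle y,Y_\ba y\rangle \le 2\Lambda\langle y,Y_\ab y\rangle, \qquad \langle e,Y_\ba e\rangle \le \Lambda\|\nabla e\|^2.
\]
This proves \eqref{e.factor}.
\end{proof}

\begin{remark}
Since $\ba_\eta \in \Omega$, the adaptive method can be applied again to its own coarse problem, with $4\ell$ in place of $\ell$. Suppose that $\bar u$ is computed with relative error $\theta$ in the norm $\|\nabla\cdot\|$. The contraction factor then increases by at most $C\theta$. Indeed, $\|\nabla\bar u\| \le C\|\nabla e\|$, and the map $\bar u \mapsto \tilde u = \bar u + (\lambda^2 + L_\ba)^{-1}(L_\ab - L_\ba)\bar u$ is bounded in this norm.

With two recursive calls at each level, the contraction factors therefore satisfy $\theta_k \le C\eta^\alpha + C\theta_{k+1}^2$. We solve the last level exactly; it has a bounded number of cells. For small $\eta$, all the $\theta_k$ are then at most $2C\eta^\alpha$, whatever the number of levels.
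\end{remark}

\begin{proof}[Proof of Corollary~\ref{c.fem}]
Apply Theorem~\ref{t.main} with $\ell = r = 1$ and $h \in (\frac12H^{1/2},H^{1/2}]$, and let $\bar u$ be as in \eqref{e.L2}. Let $Z_t$ be the set of points of $U$ within distance $t$ of $\partial U$ or of a face of a cube of $\Q_h$. With $\rho := H^{3/4}$, interior regularity for constant coefficients and \eqref{e.meyers.global} give
\[
\|\nabla^2\bar u\|_{L^2(U\setminus Z_\rho)} \le C\rho^{-1}\|f\|, \qquad \|\nabla\bar u\|_{L^2(Z_{4\rho})} \le C(\rho/h)^\gamma\|f\|.
\]
The Scott--Zhang interpolant $\Pi$ preserves null boundary values. On each element, the $L^2$ norm of $\nabla(\bar u - \Pi\bar u)$ is bounded both by $C\|\nabla\bar u\|$ and by $CH\|\nabla^2\bar u\|$, with norms taken on the surrounding patch \cite{SZ}. We use the first bound for the patches which meet $Z_\rho$, and the second for the others. Thus
\[
\|\nabla(\bar u - \Pi\bar u)\| \le C(H^{\frac14} + H^{\frac\gamma4})\|f\|.
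\]
By C\'ea's lemma, the Galerkin solution $u_H$ for $\ab$ obeys the same bound. It does not change if $\ab$ is replaced by its mean on each element. We conclude by the Poincar\'e inequality and \eqref{e.L2}.
\end{proof}

\section{Proof of Proposition~\ref{p.lower}}
\label{s.lower}

\begin{proof}[Proof of (i)]
We construct a laminate which oscillates by about $n^{-1/2}$ on each of $n$ scales. Let $X_0 := 0$ on $[0,1)$. For $0 \le j \le n$, call a dyadic interval of length $2^{-j}$ \emph{active} if $|X_j| < 2\sqrt n$ on it. Define $X_{j+1} := X_j + 1$ on the left half of each active interval, $X_{j+1} := X_j - 1$ on its right half, and $X_{j+1} := X_j$ elsewhere.

Then $|X_{n+1}| \le 3\sqrt n$. Since $\int_0^1 X_n^2 \le n$, the active intervals of length $2^{-n}$ have total length at least $\frac34$. All their ancestors are active. We define $1$-periodic functions by
\[
\beta := \frac{1 + \Lambda^{-1}}2 + \frac{1 - \Lambda^{-1}}{6\sqrt n}X_{n+1}, \qquad \ba(x) := \beta(x_1)^{-1}I,
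\]
so that $\ba \in \Omega$.

Let $Q$ be a cube of the partition, rescaled to $[0,1)^d$, and let $\beta_Q$ be the mean of $\beta$ over it. Since $\phi_{Q,i} = 0$ for $i \ge 2$, the matrix $\ba(Q)$ is diagonal. Set $v := x_1 + \phi_{Q,1}$ and $v_0(x) := \beta_Q^{-1}\int_0^{x_1}\beta$. The flux of $v_0$ is the constant $\beta_Q^{-1}e_1$, and hence
\[
\ba(Q)_{11} - \beta_Q^{-1} = \int_Q\nabla(v - v_0)\cdot\ba\nabla(v - v_0) \ge 0.
\]
Suppose that $Q$ projects onto an active interval. Then $v_0 - x_1$ is a sum of nonnegative tent functions, and is at least $cn^{-1/2}\min(x_1,1-x_1)$. The function $v - v_0$ vanishes on $\{x_1 = 0\}$ and equals $x_1 - v_0$ on $\{x_2 = 0\}$. By the Poincar\'e and trace inequalities, the integral above is then at least $c/n$. It follows that
\begin{equation}
\label{e.bias}
\int_{\square_z}(\bb^{-1})_{11} \le \int_0^1\beta - \frac cn \qquad\text{for every } z \in \Z^d.
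\end{equation}

Let $\eps := \sup_r\dd_1(\ba,\bb;U_r)$. By \eqref{e.d.Y}, we have $Y^1_\bb \le (1 + C\eps)Y^1_\ba$ on each $U_r$. Taking inverses and rescaling, we find that on $U$,
\[
r^{-2} + L_{\ba(r\cdot)}^{-1} \le (1 + C\eps)\big(r^{-2} + L^{-1}_{\bb(r\cdot)}\big).
\]
Along a sequence $r \to \infty$, the rescaled fields have $H$-limits, and these satisfy $\bb_\infty \le (1 + C\eps)\ba_\infty$ in $U$. For the laminate, $(\ba_\infty^{-1})_{11} = \int_0^1\beta$. On the other hand, \eqref{e.bias} and Proposition~\ref{p.H}(iv) give $(\bb_\infty^{-1})_{11} \le \int_0^1\beta - c/n$. Hence $\eps \ge c/n$.
\end{proof}

\begin{proof}[Proof of (ii)]
We count dimensions. Let $a_0 := (1+\Lambda)/2$. Consider fields $\ba = a_0I + \mathbf p + \mathbf q$ of period $20dK$, where $\mathbf p$ and $\mathbf q$ are symmetric and small in $L^\infty$. In the period cell centered at the origin, $\mathbf p$ is supported in $\square_0$, and $\mathbf q$ is supported in the annulus $W := \{4dK < |x| < 5dK\}$. Let $\Phi_{\mathbf q}(\mathbf p)$ be the $(1,1)$ entry of the homogenized matrix of $\ba$.

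Suppose that the rule $\Psi$ always preserves the homogenized matrix. No window $z + [-K,K]^d$ meets the supports of both $\mathbf p$ and $\mathbf q$. The upscaled field thus depends on $\mathbf p$ only through a fixed number $N(K,d)$ of real parameters, namely its values on the cells near $\square_0$, and these do not depend on $\mathbf q$. For fixed $\mathbf q$, its homogenized matrix is a smooth function of these parameters. For any $\mathbf q_0,\ldots,\mathbf q_N$, the range of
\[
\Phi := (\Phi_{\mathbf q_0},\ldots,\Phi_{\mathbf q_N})
\]
is therefore contained in a smooth image of an open subset of $\R^N$. It is thus a null set in $\R^{N+1}$.

Let $v_{\mathbf q}$ be $x_1$ plus the periodic corrector of $a_0I + \mathbf q$. The derivative of $\Phi_{\mathbf q}$ at zero is a positive multiple of $\mathbf p \mapsto \int_{\square_0}\nabla v_{\mathbf q}\cdot\mathbf p\nabla v_{\mathbf q}$. We claim that the fields $\nabla v_{\mathbf q}\otimes\nabla v_{\mathbf q}$ span an infinite-dimensional subspace of $L^1(\square_0)$. Given the claim, we can choose the $\mathbf q_i$ so that $\Phi$ is a submersion at zero, which is a contradiction.

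If the span were finite-dimensional, it would be closed. It would then contain the derivative at $t = 0$ along $t\mathbf q$, which is
\[
e_1\otimes\nabla\psi + \nabla\psi\otimes e_1, \qquad\text{where } \psi \text{ is periodic and } {-a_0}\Delta\psi = \nabla\cdot(\mathbf qe_1).
\]
But $\psi$ can be made to agree on $\square_0$ with any harmonic polynomial. To see this, cut off the polynomial inside $W$ to define $\psi$. Then $\Delta\psi \in C_c^\infty(W)$ has mean zero. Since $W$ is connected, $-a_0\Delta\psi$ is the divergence of a vector field in $C_c^\infty(W)$, and every such vector field is of the form $\mathbf qe_1$. This proves the claim.
\end{proof}

\appendix

\section{Classical estimates}

All the fields below belong to $\Omega_{1/2}$.

\begin{proposition}[Meyers estimate]
\label{p.meyers}
There exist $\gamma > 0$ and $C$, depending only on $(\Lambda,d)$, such that for every cube $Q$, measurable $Z \subseteq 2Q$ and $u \in H^1(3Q)$,
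\begin{equation}
\label{e.meyers.local}
\|\nabla u\|_{L^2(Z)} \le C\Big(\frac{|Z|}{|Q|}\Big)^\gamma\big(\|\nabla u\|_{L^2(3Q)} + \ell_Q\|L_\bb u\|_{L^2(3Q)}\big).
\end{equation}
Let $V = \Rd$, or $V = U_r$ with $r \ge \ell$. If $Z \subseteq V$ fills at most a fraction $\theta$ of each cube of $\Q_\ell$, then for $u \in H^1_0(V)$,
\begin{equation}
\label{e.meyers.global}
\|\nabla u\|_{L^2(Z)} \le C\theta^\gamma\|u\|_{\bb,\ell}.
\end{equation}
When $V = U_r$, the constants also depend on $U$.
\end{proposition}

\begin{proof}
The first bound follows from H\"older's inequality and the interior $L^p$ estimate for the gradient, which holds for some $p > 2$. The second follows by summing this estimate and its version at a Lipschitz boundary over $\Q_\ell$. See \cite{Mey} and \cite[Chapter 6]{Giu}.
\end{proof}

\begin{proposition}[Decay of the resolvent]
\label{p.decay}
Let $f \in L^2(\Rd)$ and $u := G^1_\bb f$. For every measurable $Z \subseteq \Rd$,
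\[
\|u\|_{L^2(Z)} + \|\nabla u\|_{L^2(Z)} \le Ce^{-c\dist(Z,\operatorname{supp}f)}\|f\|.
\]
If $f$ has compact support, then $\int u = \int f$.
\end{proposition}

\begin{proof}
Test the equation with $e^{2c\psi}u$, where $\psi := \min(\dist(\cdot,\operatorname{supp}f),n)$ and $c$ is small, and let $n \to \infty$. For the second claim, test with cutoff functions increasing to $1$.
\end{proof}

The last statement collects standard properties of $H$-convergence; see \cite{MT} and \cite[Chapter 1]{All}. On $\Rd$, convergence is understood on every bounded open set.

\begin{proposition}[$H$-convergence]
\label{p.H}
\leavevmode
\begin{enumerate}
\item[(i)] Every sequence of fields has a subsequence $\bb_n$ which $H$-converges to a symmetric field $\bb_\infty$ with the same ellipticity bounds.
\item[(ii)] Let $V$ be bounded and open. If $u_n \rightharpoonup u$ in $H^1(V)$ and $L_{\bb_n}u_n$ is bounded in $L^2(V)$, then $\bb_n\nabla u_n \rightharpoonup \bb_\infty\nabla u$ in $L^2(V)$. If also $v_n \rightharpoonup v$ in $H^1(V)$, then $\nabla v_n\cdot\bb_n\nabla u_n \to \nabla v\cdot\bb_\infty\nabla u$ in distributions. In particular, resolvents and solutions of Dirichlet problems converge weakly.
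\item[(iii)] The limit is local: on an open set, it depends only on the restrictions of the $\bb_n$ to that set. It is their uniform limit if they have one.
\item[(iv)] The field $\bb_\infty^{-1}$ is bounded above by every weak-$*$ limit point of $\bb_n^{-1}$.
\end{enumerate}
\end{proposition}

We also used that, for symmetric fields, the inequality $L_\ba \le L_\bb$ between forms implies $\ba \le \bb$ almost everywhere. This follows by testing with $\varphi(x)\cos(tp\cdot x)$ and letting $t \to \infty$.

\end{document}
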